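\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{enumitem}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cov}{\mathrm{Cov}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\Bet}{\mathrm{Beta}}
\newcommand{\pth}[1]{\left( #1 \right)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\title{A Sharp Tail Inequality for Order Statistics,\\ the Stringer Bound, and Loose Hamilton Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X_{(1)}\ge\dots\ge X_{(n)}$ be the order statistics of independent nonnegative random variables with means at most one. We prove the sharp inequality
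\[
\bP\pth{\sum_{r=1}^n w_rX_{(r)}\ge1}\le\max_{1\le r\le n}\bP\big(\Bin(n,w_1+\dots+w_r)\ge r\big)
\]
for all weights $0\le w_1\le\dots\le w_n\le1-\sum_r w_r$, and for arbitrary nonnegative weights when the right-hand side is at most $0.2846$. Equal weights give Feige's inequality. Two consequences follow. First, the Stringer confidence bound, used in auditing since 1963, is valid for every sample size at every confidence level of at least $71.6\%$. Second, we determine the asymptotic minimum $d$-degree thresholds in $k$-uniform hypergraphs, for all $k$ and $d$, for loose Hamilton cycles and for almost perfect tilings by any complete $k$-partite hypergraph.
\end{abstract}

\section{Introduction}

How likely can a statistic of independent nonnegative random variables be to take a large value, if only the means are known? For the sum, the answer was conjectured by Samuels \cite{Samuels} and proved by Ling \cite{Ling}, and Han and Nie \cite{HanNie} refined it in terms of a conditional expectation. Its best known case is the following conjecture of Feige \cite{Feige}.

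\begin{thm}\label{thm:feige}\cite{FHWYZZ,NieWei}
If $X_1,\dots,X_n$ are independent and nonnegative with $\bE[X_i]\le1$, then
\[
\bP\pth{\sum_{i=1}^nX_i\ge n+1}\le1-\pth{\frac n{n+1}}^n.
\]
\end{thm}

Such inequalities are closely tied to distribution-free inference for a mean \cite{Gaffke,VT} and to degree conditions for spanning structures in hypergraphs \cite{AFHRRS}. In both subjects, basic open questions concern sums in which the weight of an observation depends on its rank. These are not sums of independent terms, so Samuels' inequality does not apply. Our main result gives their exact worst-case tail.

\begin{thm}\label{thm:main}
Let $X_1,\dots,X_n$ be independent and nonnegative with $\bE[X_i]\le1$, and let $X_{(1)}\ge\dots\ge X_{(n)}$ be their order statistics. Let $w_1,\dots,w_n\ge0$ have partial sums $W_r=w_1+\dots+w_r\le1$, and put
\[
\alpha:=\max_{1\le r\le n}\bP\big(\Bin(n,W_r)\ge r\big).
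\]
Suppose that one of the following conditions holds:
\begin{enumerate}[label=(\alph*)]
\item $W_r+(n+1-r)w_r\le1$ for $2\le r\le n$. This is the case if $w_1\le\dots\le w_n\le1-W_n$.
\item $\alpha\le\alpha_*:=e^{-\xi_*}=0.2846\ldots$, where $\xi_*=1.2564\ldots$ is the positive root of $e^\xi=1+2\xi$.
\end{enumerate}
Then
\[
\bP\pth{\sum_{r=1}^nw_rX_{(r)}\ge1}\le\alpha.
\]
\end{thm}

The bound is always attained: for a maximizing index $r$, let each $X_i$ equal $1/W_r$ with probability $W_r$ and $0$ otherwise. When all weights are $1/(n+1)$, the maximum is at $r=1$ by Gr\"unbaum's inequality \cite{Grunbaum}, and we recover Theorem~\ref{thm:feige}. Some condition on the weights is necessary. If $n=2$ and $w_1=w_2=2/5$, then $\alpha=16/25$, but $X_1=1$ and $X_2\in\{0,3/2\}$ with mean one give probability $2/3$.

Our first application is statistical. Fix $\alpha\in(0,1)$. Define the binomial confidence limits $p_0<\dots<p_{n-1}$ by $\bP(\Bin(n,p_j)\le j)=\alpha$, and let $p_n=1$. Given observations $Z_{(1)}\ge\dots\ge Z_{(n)}$ in $[0,1]$, Stringer \cite{Stringer} proposed
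\[
\mathrm{SB}_\alpha:=p_0+\sum_{j=1}^n(p_j-p_{j-1})Z_{(j)}
\]
as an upper confidence bound for the mean. It became a standard tool of financial auditing, and it has long been conjectured to have coverage at least $1-\alpha$. Bickel \cite{Bickel} obtained asymptotic and partial finite-sample results. Pap and van Zuijlen \cite{PvZ} showed that the bound is asymptotically valid for $\alpha\le1/2$ but not for $\alpha>1/2$. We know of no earlier proof covering all $n$ at any fixed level.

\begin{corollary}\label{cor:stringer}
Let $Z_1,\dots,Z_n$ be independent random variables in $[0,1]$ with common mean $\mu$. For every $n\ge1$ and $0<\alpha\le\alpha_*$, we have $\bP(\mathrm{SB}_\alpha\ge\mu)\ge1-\alpha$.
\end{corollary}

This includes the usual levels of $90\%$, $95\%$ and $99\%$. We do not settle the range $\alpha_*<\alpha\le1/2$.

Our second application concerns $k$-uniform hypergraphs, or \emph{$k$-graphs}. For $1\le d<k$, let $\delta_d(H)$ be the least number of edges of $H$ containing a given $d$-set. For positive integers $a_1\le\dots\le a_k$, let $K(a_1,\dots,a_k)$ be the complete $k$-partite $k$-graph with these part sizes, and put
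\[
\tau_d(a_1,\dots,a_k):=\max_{1\le r\le k-d}\bP\pth{\Bin\pth{k-d,\frac{a_1+\dots+a_r}{a_1+\dots+a_k}}\ge r}.
\]

\begin{thm}\label{thm:tiling}
Fix $1\le d<k$, positive integers $a_1\le\dots\le a_k$, and $\gamma>0$. For large $n$, every $k$-graph $H$ on $n$ vertices with
\[
\delta_d(H)\ge\big(\tau_d(a_1,\dots,a_k)+\gamma\big)\binom{n-d}{k-d}
\]
has vertex-disjoint copies of $K(a_1,\dots,a_k)$ covering all but at most $\gamma n$ vertices. The constant $\tau_d(a_1,\dots,a_k)$ is best possible.
\end{thm}

A \emph{loose cycle} is a cyclic sequence of edges in which consecutive edges share exactly one vertex and all other pairs are disjoint. It is a \emph{Hamilton} cycle if it covers every vertex.

\begin{thm}\label{thm:loose}
Fix $k\ge3$, $1\le d<k$, and $\gamma>0$. For large $n$ divisible by $k-1$, every $k$-graph $H$ on $n$ vertices with
\[
\delta_d(H)\ge\big(\tau_d(1,1,2,\dots,2)+\gamma\big)\binom{n-d}{k-d}
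\]
has a loose Hamilton cycle. The constant $\tau_d(1,1,2,\dots,2)$ is best possible.
\end{thm}

Theorem~\ref{thm:tiling} was known for graphs \cite{Komlos}, for $d=k-1$ \cite{Mycroft}, and for $k=3$ \cite{HZZ}; see also Lang \cite{Lang} for $d=k-2$. Theorem~\ref{thm:loose} was known for $d=k-1$ \cite{KO,HS,KKMO}, for $d=k-2$ \cite{BHS,BMSSS}, and in some further cases with $d$ large \cite{GHSW}. The term $r=1$ of the threshold is the familiar $1-(1-\frac1{2k-2})^{k-d}$, but it is not always the largest. For $d=1$ and $k\to\infty$, this term tends to $1-e^{-1/2}<0.4$, while the terms with $r\approx k/2$ tend to $1/2$.

As in the proofs of Theorem~\ref{thm:feige}, we use a theorem of Vlassis and Thomas \cite{VT} to pass to volumes of caps of a simplex. The new ingredient is an extension of Gr\"unbaum's inequality for the simplex to points other than the centroid (Theorem~\ref{thm:cap}). In the spirit of \cite{HanNie}, we deduce it from a stronger bound that involves a conditional mean (Lemma~\ref{lem:refined}).

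Section~\ref{sec:2} proves Theorem~\ref{thm:main} under condition (a). Section~\ref{sec:3} treats condition (b) and the Stringer bound, and Section~\ref{sec:4} contains the hypergraph results.

\section{Proof of Theorem~\ref{thm:main}(a)}\label{sec:2}

Let $N=n+1$, let $E_0,E_1,\dots,E_N$ be independent standard exponential variables, and put $D_i=E_i/(E_1+\dots+E_N)$. Then $D=(D_1,\dots,D_N)$ is uniform on the simplex. We rely on the following result, conjectured by Gaffke \cite{Gaffke}.

\begin{thm}\label{thm:vt}\cite{VT}
For $x\in[0,\infty)^n$, let $K(x)=\bP(\sum_{i=1}^nx_iD_i\le1)$. If $X_1,\dots,X_n$ are independent and nonnegative with $\bE[X_i]\le1$, then $\bP(K(X)\le\alpha)\le\alpha$ for all $\alpha\in[0,1]$.
\end{thm}

For nonzero $y\in\bR^N$ and $1\le l<N$, define
\[
G(y):=\bP(\langle y,D\rangle\le0)=\bP\pth{\sum_{i=1}^Ny_iE_i\le0},\qquad F_l(x):=\bP(D_1+\dots+D_l\ge x).
\]
The function $G$ is continuous, symmetric, and invariant under positive scaling. Since $D_1+\dots+D_l$ has law $\Bet(l,N-l)$, we have
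\begin{equation}\label{eq:binomial}
F_l(x)=\bP(\Bin(n,x)\le l-1)=\bP(\Bin(n,1-x)\ge N-l),\qquad0\le x\le1.
\end{equation}
We call the distinct values among the coordinates of $y$ its \emph{levels}. Our aim is to show that the largest caps come from vectors with two levels.

\subsection{Derivatives of the cap volume}

Let $\Omega$ be the set of $y$ with both a negative and a positive coordinate. For $y\in\Omega$, let $\nu\ge2$ be the number of nonzero coordinates, and let $f$ be the density of $\sum_iy_iE_i$, which is positive, bounded and continuous. Define
\[
\varphi(t):=\bE[f(-tE_0)],\qquad\psi(t):=\frac1{\varphi(t)},\qquad\theta(t):=\frac{\varphi(t)}{(N-1)\varphi(0)}.
\]
These functions also depend on $y$. The number $\varphi(t)$ is the density of $tE_0+\sum_iy_iE_i$ at zero, and it is smooth in $t\ne0$. Geometrically, $\theta(y_i)$ is the conditional mean of $D_i$ given $\langle y,D\rangle=0$. The device of differentiating by adding an exponential variable is familiar from \cite{BDHP,SB}.

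We write $g[s,t]$ and $g[r,s,t]$ for divided differences, with $g[t,t]=g'(t)$, and set
\[
\mathcal Ag(t):=(tg(t))'+\sum_{i=1}^Ny_i\,g[t,y_i].
\]
Let $\omega(t)=|t|^{1-N}\prod_i|t-y_i|$. If $t$ is neither zero nor a level, then
\begin{equation}\label{eq:factor}
\frac{t\omega'(t)}{\omega(t)}=1+\sum_i\frac{y_i}{t-y_i},\qquad
\mathcal Ag(t)=\frac{t\,(\omega g)'(t)}{\omega(t)}-\sum_i\frac{y_i\,g(y_i)}{t-y_i}.
\end{equation}

\begin{lemma}\label{lem:identities}
Near a point of $\Omega$, the function $\varphi(t)$ is $C^{\nu-2}$ jointly in $(t,y)$, and $G$ is $C^{\nu-1}$. Moreover,
\begin{gather}
\partial_{y_i}G=-\varphi(y_i),\qquad\partial_{y_i}\varphi(t)=\varphi[t,y_i]\quad(\text{for fixed $t$, if }\nu\ge3),\label{eq:derivatives}\\
\sum_i\theta(y_i)=1,\qquad\sum_iy_i\theta(y_i)=0,\qquad\mathcal A\varphi(t)=0\quad(t\ne0).\label{eq:stein}
\end{gather}
\end{lemma}

\begin{proof}
Let $P(s)=\prod_i(1+y_is)$. By Fourier inversion, with integrals along the imaginary axis,
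\[
G(y)=\frac12+\frac1{2\pi\mathrm i}\,\mathrm{p.v.}\!\int\frac{ds}{sP(s)},\qquad\varphi(t)=\frac1{2\pi\mathrm i}\int\frac{ds}{(1+ts)P(s)}.
\]
On this axis, $|1+ts|\ge1$ and $1/|P(s)|=O((1+|s|)^{-\nu})$ locally uniformly in $y$. Each derivative costs at most a factor $O(|s|)$. This gives the smoothness and, by differentiation under the integral, \eqref{eq:derivatives}. The three identities in \eqref{eq:stein} say that the $s$-derivatives of $s/P(s)$, $1/P(s)$ and $s/((1+ts)P(s))$, respectively, integrate to zero.
\end{proof}

\subsection{Vectors with three levels}

We first study three levels of which the middle one is simple.

\begin{lemma}\label{lem:three}
Let $N=j+1+m$ with $j,m\ge1$. Let $q_1,q_2,q_3>0$ have sum one and satisfy $q_1\ge jq_2$. For $s\in[0,1]$, put
\[
y^s:=(\underbrace{0,\dots,0}_{j},s,\underbrace{1,\dots,1}_{m})-(sq_2+q_3)(1,\dots,1),\qquad g(s):=G(y^s).
\]
Then every critical point of $g$ in $(0,1)$ is a strict local minimum. Consequently,
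\[
g(s)\le\max\{g(0),g(1)\}=\max\{F_{j+1}(q_1+q_2),F_j(q_1)\}
\]
for all $s$, and $g(s)\le F_j(q_1)$ if $s$ is a critical point.
\end{lemma}

\begin{proof}
The consequences hold because $g$ then has no interior local maximum. Fix a critical point $s$, and rescale $y^s$ to a vector $y$ with levels $-1<b<c$, where $c>0$. The level triples of the vectors $y^s$ span the plane orthogonal to $(q_1,q_2,q_3)$. By \eqref{eq:derivatives} and \eqref{eq:stein}, criticality is therefore equivalent to
\begin{equation}\label{eq:critical}
(q_1,q_2,q_3)=\big(j\theta(-1),\theta(b),m\theta(c)\big).
\end{equation}

\emph{Case 1: $b=0$.} Here $q_2=1/(j+m)$, so $q_1\ge j/(j+m)$ and $0<q_3\le(m-1)/(j+m)$. In particular, $m\ge2$. Also $s=q_3/(q_1+q_3)$. Let $J$ be the distribution function of $\Bet(m,j)$, and let $V=(q_2-D_{j+1})/(1-D_{j+1})$. Conditioning on $D_{j+1}$ gives $g(s+\varepsilon)=\bE[J(s+\varepsilon V)]$. We have $\bE[V]=0$, and $\bE[V^2]<\infty$ since $j+m\ge3$. Thus
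\[
g(s+\varepsilon)=g(s)+\tfrac12\varepsilon^2J''(s)\,\bE[V^2]+o(\varepsilon^2).
\]
Finally, $J''(s)$ has the sign of $(m-1)q_1-(j-1)q_3$, which is positive.

\emph{Case 2: $b\ne0$.} By \eqref{eq:critical}, the assumption $q_1\ge jq_2$ says that $\sigma:=\psi[-1,b]\ge0$. Let $v$ equal $\psi(-1)/j$ in the first $j$ coordinates, $-\psi(b)$ in the next one, and $0$ in the rest. Its level triple is orthogonal to $(q_1,q_2,q_3)$, and $v$ is not parallel to $y$. Hence $y+\varepsilon v$ is, up to scaling, a local reparametrization of our family. By \eqref{eq:derivatives}, the Hessian of $G$ has off-diagonal entries $-\varphi[y_i,y_l]$ and diagonal entries $-2\varphi'(y_i)$. So it suffices to prove that
\[
Q:=\frac{d^2}{d\varepsilon^2}G(y+\varepsilon v)\Big|_{\varepsilon=0}=\pth{1+\frac1j}\psi'(-1)+2\psi'(b)-2\sigma
\]
is positive. Put
\[
A=j(1+c)\varphi(-1),\qquad C=b(c-b)\varphi(b),\qquad\kappa=(m-1)c+b-j.
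\]
At $t=-1$ and $t=b$, the equation $\mathcal A\varphi=0$ reads
\begin{align*}
(j+1)\varphi'(-1)&=\varphi(-1)+b\varphi[-1,b]+mc\,\varphi[-1,c],\\
2b\varphi'(b)&=-\varphi(b)+j\varphi[-1,b]-mc\,\varphi[b,c].
\end{align*}
Substitute $mc\,\varphi(c)=j\varphi(-1)-b\varphi(b)$, from \eqref{eq:stein}, and $\varphi[-1,b]=-\sigma\varphi(-1)\varphi(b)$. This gives
\begin{equation}\label{eq:slopes}
\pth{1+\frac1j}\psi'(-1)=\frac{\kappa-1+\sigma C}{A},\qquad2\psi'(b)=\frac{\sigma A-\kappa-b}{C}.
\end{equation}

We now express $Q$ through an auxiliary random variable. Let $I=[-1,b]$ if $b<0$, and $I=[b,c]$ if $b>0$. Let $Y$ take values in $I$ with density proportional to
\[
\rho(t)=|t|^{-N}(1+t)^{j-1}(c-t)^{m-1}.
\]
Write $u=\bE[Y]$ and $h(t)=(t+1)(t-b)$. By \eqref{eq:factor} and \eqref{eq:stein}, in the interior of $I$ we have
\[
(\omega\varphi)'(t)=\frac{\omega(t)}t\cdot\frac{A(t-b)-C(t+1)}{(t+1)(t-b)(t-c)}=\pm\rho(t)\big(A(t-b)-C(t+1)\big),
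\]
with a constant sign. Since $\omega$ vanishes at both ends of $I$, integration yields
\[
A(u-b)=C(u+1)=:R.
\]
The number $R$ has the sign of $b$. Inserting this into \eqref{eq:slopes}, we get
\begin{equation}\label{eq:Q}
Q=-\frac{(1+b)(\kappa+u)}R+\frac{\sigma(1+b)^2}{h(u)}.
\end{equation}
The function $t(c-t)h(t)\rho(t)$ also vanishes at both ends of $I$. Its derivative is $\rho(t)$ times
\[
t(1+t)(c-t)-(t-b)\big(j(c-t)+mc(1+t)\big)=b(c-b)(t+1)-j(1+c)(t-b)-h(t)(t+\kappa).
\]
Therefore
\[
\bE[h(Y)(Y+\kappa)]=R\,\psi(b)-R\,\psi(-1)=R\sigma(1+b).
\]
The left-hand side equals $(\kappa+u)\bE[h(Y)]+\cov(Y,h(Y))$. Eliminating $\kappa+u$ from \eqref{eq:Q} gives
\[
Q=\frac{(1+b)\cov(Y,h(Y))}{R\,\bE[h(Y)]}+\sigma(1+b)^2\pth{\frac1{h(u)}-\frac1{\bE[h(Y)]}}.
\]
In the interior of $I$, the convex function $h$ has the sign of $b$. So $R\,\bE[h(Y)]>0$, and the second term is nonnegative by Jensen's inequality.

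It remains to see that $\cov(Y,h(Y))>0$. If $b>0$, this holds because $h$ is strictly increasing on $I$. If $b<0$, then $\rho$ is strictly increasing on $I$. Let $t_0$ be the midpoint of $I$, so that $h(Y)$ equals $|Y-t_0|^2$ minus a constant. The function
\[
\bE\big[Y-t_0\,\big|\,|Y-t_0|=r\big]=r\,\frac{\rho(t_0+r)-\rho(t_0-r)}{\rho(t_0+r)+\rho(t_0-r)}
\]
is strictly increasing in $r$, so the covariance is again positive.
\end{proof}

\subsection{A bound in terms of a conditional mean}

The next lemma bounds the volume of an arbitrary cap using a single conditional mean.

\begin{lemma}\label{lem:refined}
Let $y\in\Omega$ have lowest level $a$, with multiplicity $j$. Then
\begin{equation}\label{eq:refined}
G(y)\le\max_{j\le l<N}F_l\big(l\,\theta(a)\big).
\end{equation}
\end{lemma}

\begin{proof}
Rescale so that $a=-1$. Consider all vectors in $[-1,\infty)^N$ with at least $j$ coordinates equal to $-1$ and with the same value of $G$ as $y$. Since this value lies in $(0,1)$, they form a compact subset of $\Omega$. Increasing $j$ or $\theta(-1)$ can only decrease the right-hand side of \eqref{eq:refined}. We may therefore assume that $y$ maximizes $\theta(-1)$ on this set, and redefine $j$ as the multiplicity of $-1$ in this maximizer.

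Two cases are immediate. If $y$ has two levels $-1$ and $c$, then \eqref{eq:stein} gives $j\theta(-1)=c/(1+c)$, so $G(y)=F_j(j\theta(-1))$. If $\nu=2$, with nonzero coordinates $-1$ and $c$, then \eqref{eq:stein} gives $x:=(N-1)\theta(-1)=c/(1+c)$, so $G(y)=1-x\le1-x^{N-1}=F_{N-1}(x)$. From now on, $\nu\ge3$ and there are at least three levels.

\emph{Step 1: the first-order condition.} Freeze the coordinates equal to $-1$ and vary the others. By \eqref{eq:derivatives},
\[
\partial_{y_i}\log\theta(-1)=\frac{\varphi[-1,y_i]}{\varphi(-1)}-\frac{\varphi[0,y_i]}{\varphi(0)}=\varphi(y_i)\,\psi[-1,0,y_i].
\]
The partial derivatives of $G$ are nonzero, so $y$ is a critical point of $\mathcal L=\log\theta(-1)+\lambda G$ for some $\lambda\in\bR$. We have
\[
\partial_{y_i}\mathcal L=\Phi(y_i),\qquad\text{where}\quad\Phi(t):=\varphi(t)\big(\psi[-1,0,t]-\lambda\big).
\]
Let $p(t)=\lambda t^2+\lambda_1t+\lambda_0$ agree with $\psi$ at $-1$ and $0$. Criticality says that $p$ agrees with $\psi$ at every level, and that $p'(0)=\psi'(0)$ if $0$ is a level. Using $\sum_iy_i\varphi(y_i)=0$, we find that wherever $p(t)\ne0$,
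\[
\sum_iy_i\,(1/p)[t,y_i]=-\frac1{p(t)}\sum_iy_i\varphi(y_i)\big(\lambda(t+y_i)+\lambda_1\big)=-\frac\lambda{p(t)}\sum_iy_i^2\varphi(y_i).
\]
At $t=0$, the left-hand side is $\sum_i(\varphi(y_i)-\varphi(0))=-1/p(0)$ by \eqref{eq:stein}. Hence $\lambda\sum_iy_i^2\varphi(y_i)=1$. It follows that $\lambda>0$ and $\mathcal A(1/p)=-tp'/p^2$. The function $\eta:=\varphi-1/p$ vanishes at $0$ and at every level. By \eqref{eq:factor} and \eqref{eq:stein}, away from these points and the zeros of $p$,
\begin{equation}\label{eq:eta}
\frac{(\omega\eta)'(t)}{\omega(t)}=\eta'(t)+\frac{\eta(t)}t\pth{1+\sum_i\frac{y_i}{t-y_i}}=\frac{p'(t)}{p(t)^2}.
\end{equation}

\emph{Step 2: there are exactly three levels.} Let $t_*$ be the unique zero of $p'$. We claim that $t_*$ lies strictly between any two consecutive levels that are both negative or both positive. Otherwise $p$ would be strictly monotone and positive between them. Then $\omega\eta$ would be strictly monotone there by \eqref{eq:eta}, although it vanishes at both levels.

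If $0$ is a level, then $\eta(0)=\eta'(0)=0$, and letting $t\to0$ in \eqref{eq:eta} shows that $t_*=0$. These two facts leave room for only three levels $-1<b<c$. Moreover, $t_*<b$ if $b<0$, and $t_*>b$ if $b>0$.

\emph{Step 3: the middle level is simple.} Suppose that $b$ has multiplicity $z\ge2$. We show that $\nu\ge4$ and $\Phi'(b)>0$, using the formula $\Phi(t)=-p(t)\eta(t)/(t(t+1))$.

If $b\ne0$, then clearly $\nu\ge4$. Letting $t\to b$ in \eqref{eq:eta} gives $(z+1)\eta'(b)=p'(b)/p(b)^2$. Step 2 shows that $p'(b)/b<0$, so $\Phi'(b)>0$.

If $b=0$, then $p'(0)=0$ gives $f'(0)=-\varphi'(0)=0$. If the level $-1$ or $c$ were simple, then $f$ would be a nonconstant exponential function on one side of $0$, contradicting $f'(0)=0$. So $\nu\ge4$, the function $\eta$ is $C^2$ near $0$, and $\eta(t)=\eta_2t^2+o(t^2)$. Comparing the terms of order $t$ in \eqref{eq:eta} gives $(3-\nu)\eta_2=2\lambda/p(0)^2$. Hence $\Phi'(0)=-p(0)\eta_2>0$.

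Now replace two coordinates equal to $b$ by $b+\varepsilon$ and $b-\varepsilon$. This direction is tangent to the level set of $G$. The function $\mathcal L$ is $C^2$, and its derivative in $\varepsilon$ is $2\varepsilon\Phi'(b)+o(\varepsilon)$. So its second derivative in this direction is positive, which is impossible at a constrained maximum.

\emph{Step 4: conclusion.} Apply Lemma~\ref{lem:three} with
\[
q_1=j\theta(-1),\qquad q_2=\min\{\theta(-1),\theta(b)\},\qquad q_3=1-q_1-q_2,\qquad s=\frac{1+b}{1+c}.
\]
If $\theta(b)\le\theta(-1)$, then $y=(1+c)y^s$ by \eqref{eq:stein}, and $s$ is critical by \eqref{eq:critical}. Thus $G(y)\le F_j(j\theta(-1))$. Otherwise $-q_1+bq_2+cq_3=(\theta(b)-q_2)(c-b)>0$, so $y\ge(1+c)y^s$ in every coordinate. Then
\[
G(y)\le g(s)\le\max\big\{F_j(j\theta(-1)),\,F_{j+1}((j+1)\theta(-1))\big\}.\qedhere
\]
\end{proof}

\subsection{The largest cap}

\begin{thm}\label{thm:cap}
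Let $q\in\bR^N$ be a probability vector, let $B_l=q_1+\dots+q_l$, and suppose that $B_l/l$ is nonincreasing for $1\le l<N$. Then every nonconstant $y$ with $y_1\le\dots\le y_N$ and $\langle q,y\rangle\ge0$ satisfies
\[
G(y)\le\max_{1\le l<N}F_l(B_l).
\]
\end{thm}

\begin{proof}
We may assume $q_1>0$, since $F_1(0)=1$. Subtracting a nonnegative constant from all coordinates cannot decrease $G$. So it is enough to consider a maximizer $y$ of $G$ among nondecreasing vectors with $\langle q,y\rangle=0$ and $y_N-y_1=1$. Here $y_N>0$. If $y_1=0$, then $G(y)=0$, so assume $y\in\Omega$.

Let $j$ be the multiplicity of $y_1$, and let $v_i=\mathbf 1_{\{i\le j\}}-B_j$. For small $\varepsilon$ of either sign, $y+\varepsilon v$ is nondecreasing and orthogonal to $q$. By maximality and scale invariance, $\langle\nabla G(y),v\rangle=0$. By Lemma~\ref{lem:identities}, this means that $j\theta(y_1)=B_j$. Hence $l\theta(y_1)\ge B_l$ for $j\le l<N$, and Lemma~\ref{lem:refined} completes the proof.
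\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Take $q=(1-W_n,w_n,\dots,w_1)$, so that $B_{N-r}=1-W_r$. Condition (a) says that $q_{l+1}\le B_l/l$ for $1\le l\le N-2$, which is the hypothesis of Theorem~\ref{thm:cap}. By \eqref{eq:binomial}, $\max_lF_l(B_l)=\alpha$.

On the event $\sum_rw_rX_{(r)}\ge1$, the vector $y=(-1,X_{(n)}-1,\dots,X_{(1)}-1)$ is nondecreasing and nonconstant, and $\langle q,y\rangle\ge0$. Therefore $K(X)=G(y)\le\alpha$ on this event. By Theorem~\ref{thm:vt}, the event has probability at most $\alpha$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main}(b) and Corollary~\ref{cor:stringer}}\label{sec:3}

We show that Stringer's weights satisfy condition (a) when $\alpha\le\alpha_*$. This needs a lower bound on a beta tail.

\begin{lemma}\label{lem:beta}
For $2\le l\le N-2$, we have $F_l\big((l+\frac12)/N\big)\ge\frac72e^{-5/2}>0.287$.
\end{lemma}

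\begin{proof}
Fix $m=N-l-1\ge1$, and let $l$ and $N$ vary together. Put $x_l=(l+\frac12)/N$ and $\pi_l=\bP(\Bet(l,m+1)\ge x_l)$. Let $h$ be the density of $\Bet(l+1,m+1)$. Integration by parts gives
\[
\pi_{l+1}-\pi_l=\frac{(1-x_l)h(x_l)}N-\int_{x_l}^{x_{l+1}}h(u)\,du,\qquad x_{l+1}-x_l=\frac{1-x_l}{N+1}.
\]
The function $\log h$ is concave, and its slope at $x_l$ is $l/x_l-m/(1-x_l)\le1/(2-2x_l)$. So $h\le e^{1/(2N+2)}h(x_l)\le\frac{N+1}Nh(x_l)$ on the interval of integration. Hence $\pi_{l+1}\ge\pi_l$.

For $l=2$, we have $x:=x_2\le5/8$ and $\pi_2=\frac72(1-\frac{4x}7)(1-x)^{5/(2x)-2}$. Now
\[
\pth{\frac5{2x}-2}\log(1-x)=-\frac52+\sum_{i\ge1}\frac{(4-i)x^i}{2i(i+1)}\ge-\frac52+\frac{3x}4+\frac{x^2}6-\frac{x^5}{30(1-x)}\ge-\frac52+\frac{3x}4.
\]
Also $\log(1-4x/7)\ge-3x/4$ on $[0,5/8]$, by concavity and a check at the endpoints. Thus $\pi_2\ge\frac72e^{-5/2}$.
\end{proof}

\begin{lemma}\label{lem:quantiles}
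Let $0<\alpha\le\alpha_*$, and define $B_l$ by $F_l(B_l)=\alpha$. Then $B_l/l$ is nonincreasing for $1\le l\le n$.
\end{lemma}

\begin{proof}
Fix $l<n$, and write $m=n-l$, $x=B_l$ and $x'=(1+1/l)x$. We must show that $F_{l+1}(x')\le\alpha$, and may assume $x'<1$. By \eqref{eq:binomial}, $F_{l+1}(x)=\alpha+\binom nlx^l(1-x)^m$. So the claim is equivalent to
\[
J:=\int_x^{x'}\pth{\frac ux}^l\frac{m(1-u)^{m-1}}{(1-x)^m}\,du\ge1.
\]
Put $z=x/(1-x)$ and $\Delta=-m\log(1-z/l)$, and substitute $u=1-(1-x)e^{-\Delta s/m}$ for $0\le s\le1$. As $u$ is concave in $s$, we have $u/x\ge1+s/l$. Therefore
\begin{equation}\label{eq:J}
J\ge\Delta\int_0^1(1+s/l)^le^{-\Delta s}\,ds.
\end{equation}

Let $l=1$. The right-hand side of \eqref{eq:J} is $1+e^{-\Delta}(e^\Delta-1-2\Delta)/\Delta$, so we need $\Delta\ge\xi_*$. Write $\alpha=e^{-\xi}$ with $\xi\ge\xi_*$. Then $z=e^{\xi/n}-1$, so $z^2\ge(\xi/n)^2e^{\xi/n}$. Using $-\log(1-z)\ge\log(1+z)+z^2$, we get
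\[
\Delta\ge\xi+\frac\xi n\pth{\xi\pth{1-\frac1n}e^{1/n}-1}\ge\xi,
\]
because $(1-1/n)e^{1/n}\ge\sqrt e/2>1/\xi_*$ for $n\ge2$.

Let $l\ge2$. Lemma~\ref{lem:beta} gives $x\ge(l+\frac12)/N$, so $z/l\ge(1+\frac1{2l})/(m+\frac12)$. Put $\delta=\log(1+1/l)$. Since $-\log(1-t)\ge t/(1-t/2)$, we obtain
\[
\Delta\ge1+\frac1{2l}\ge(l+1)\delta.
\]
Thus $\zeta:=\Delta-l\delta\ge\delta$, and so $(e^\zeta-1)/\zeta\ge(e^\delta-1)/\delta=1/(l\delta)$. Inserting $1+s/l\ge e^{\delta s}$ into \eqref{eq:J} gives
\[
J\ge(\zeta+l\delta)\frac{1-e^{-\zeta}}\zeta\ge(1-e^{-\zeta})+e^{-\zeta}=1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
If $\alpha=0$, all weights vanish. Otherwise take $B_l$ from Lemma~\ref{lem:quantiles}. By \eqref{eq:binomial}, $W_r\le1-B_{N-r}$ for all $r$. With $X_{(n+1)}=0$, we have
\[
\sum_rw_rX_{(r)}=\sum_rW_r\big(X_{(r)}-X_{(r+1)}\big),
\]
so raising each $W_r$ to $1-B_{N-r}$ can only increase the statistic. The new weights are nonnegative, give the same $\alpha$, and satisfy condition (a) by Lemma~\ref{lem:quantiles}.
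\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stringer}]
If $\mu=1$, then $\mathrm{SB}_\alpha=1$ almost surely. Otherwise let $X_i=(1-Z_i)/(1-\mu)$ and $w_r=p_{n+1-r}-p_{n-r}$. Then $W_r=1-p_{n-r}$, so $\bP(\Bin(n,W_r)\ge r)=\alpha$ for every $r$. Since $1-\mathrm{SB}_\alpha=(1-\mu)\sum_rw_rX_{(r)}$, Theorem~\ref{thm:main}(b) gives $\bP(\mathrm{SB}_\alpha\le\mu)\le\alpha$.
\end{proof}

\section{Theorem~\ref{thm:main} implies Theorems~\ref{thm:tiling} and~\ref{thm:loose}}\label{sec:4}

In this section, $n$ is the number of vertices of $H$. The notation $a\ll b$ means that $a$ is chosen sufficiently small in terms of $b$ and the fixed parameters.

\subsection{Tilings}

Write $w_i=a_i/(a_1+\dots+a_k)$, $W_r=w_1+\dots+w_r$, and $\tau=\tau_d(a_1,\dots,a_k)$. A \emph{fractional tiling} of a $k$-graph gives a weight $z(e)\ge0$ to each ordering $e=(v_1,\dots,v_k)$ of each edge. This puts a load $w_iz(e)$ on $v_i$, and the total load on each vertex must be at most one. The \emph{size} of the tiling is $\sum_ez(e)$. The next proof follows the duality argument of \cite{AFHRRS}.

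\begin{lemma}\label{lem:fractional}
Let $1/t\ll\varepsilon\ll\beta<1/4$. Let $R$ be a $k$-graph on $t$ vertices in which all but at most $\varepsilon t^d$ of the $d$-sets have degree at least $(\tau+\beta)\binom{t-d}{k-d}$. Then $R$ has a fractional tiling of size at least $(1-2\beta)t$.
\end{lemma}

\begin{proof}
Suppose not. By linear programming duality, there is $x\colon V(R)\to[0,\infty)$ with $\sum_vx(v)<(1-2\beta)t$ and $\sum_iw_ix(v_i)\ge1$ for every ordered edge. Let $L_0$ consist of $\lceil\beta t\rceil$ vertices with the smallest values of $x$, and let $c$ be the largest of these values. Then $c<1$ and $\sum_v\max\{x(v),c\}\le t$. So the function $x'=\max\{x-c,0\}/(1-c)$ has average at most one.

The set $L_0$ contains a $d$-set $L$ of degree at least $(\tau+\beta)\binom{t-d}{k-d}$. Order any edge containing $L$ so that $L$ comes last and $x'(v_1)\ge\dots\ge x'(v_{k-d})$. Since $x\le c+(1-c)x'$ and $x'$ vanishes on $L$, we get $\sum_{r\le k-d}w_rx'(v_r)\ge1$.

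Let $X_1,\dots,X_{k-d}$ be the values of $x'$ at independent uniform vertices. These vertices form an edge with $L$ with probability greater than $\tau$. Hence $\bP(\sum_{r\le k-d}w_rX_{(r)}\ge1)>\tau$. This contradicts Theorem~\ref{thm:main}(a), because $w_1\le\dots\le w_{k-d}\le w_k\le1-W_{k-d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tiling}]
Assume $\gamma<1$, and choose $1/t_0\ll\varepsilon\ll\gamma$. The weak regularity lemma (see \cite{HS}) splits all but at most $\varepsilon n$ vertices into $t$ clusters of equal size $m$, where $t\ge t_0$ is bounded independently of $n$, so that all but at most $\varepsilon t^k$ of the $k$-sets of clusters are regular. Here a $k$-set of clusters is \emph{regular} if passing to subsets of size at least $\varepsilon m$ changes its density by at most $\varepsilon$.

Let $R$ be the $k$-graph of regular $k$-sets with density at least $\gamma/4$. All but $O(\sqrt\varepsilon\,t^d)$ of the $d$-sets of clusters lie in at most $\sqrt\varepsilon\,t^{k-d}$ irregular $k$-sets. Averaging the degree condition over the transversals of such a $d$-set shows that its degree in $R$ is at least $(\tau+\gamma/2)\binom{t-d}{k-d}$. By Lemma~\ref{lem:fractional}, $R$ has a fractional tiling $z$ of size at least $(1-\gamma/2)t$. Taking a basic optimal solution, we may assume that at most $t$ weights are nonzero.

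For each $e=(v_1,\dots,v_k)$ with $z(e)>0$, reserve $\lfloor w_iz(e)m\rfloor$ vertices in the cluster $v_i$, with all reserved sets disjoint. As long as each of these $k$ sets has $\varepsilon m$ unused vertices, the unused vertices span density at least $\gamma/8$. By Erd\H os' theorem \cite{Erdos}, they then contain a copy of $K(a_1,\dots,a_k)$ with its $i$-th part in the $i$-th set. Removing copies greedily leaves $O(\varepsilon m)$ reserved vertices for each $e$. In total, at most $(\gamma/2+O(\varepsilon))n\le\gamma n$ vertices remain uncovered.

For sharpness, fix $r\le k-d$ and a small $\beta>0$. Take a set $U$ of $\lfloor(W_r-\beta)n\rfloor$ vertices, and let the edges be all $k$-sets with at least $r$ vertices in $U$. The minimum $d$-degree is
\[
\big(\bP(\Bin(k-d,W_r-\beta)\ge r)+o(1)\big)\binom{n-d}{k-d}.
\]
Every copy of $K(a_1,\dots,a_k)$ has at least $r$ whole parts in $U$, hence at least a fraction $W_r$ of its vertices. So every tiling misses at least $\beta n$ vertices.
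\end{proof}

\subsection{Loose Hamilton cycles}

We use the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}. A \emph{path} is a linear sequence of edges that intersect as in a loose cycle, together with two \emph{ends}, which are vertices of degree one in its first and last edges. A \emph{link} is a path with two edges.

\begin{proof}[Proof of Theorem~\ref{thm:loose}]
Choose constants
\[
1/n\ll1/L\ll\rho\ll\beta\ll c_2\ll c_1\ll\varepsilon\ll\eta\ll\gamma,1/k.
\]

\emph{Step 1: links.} Call a pair of vertices \emph{heavy} if it lies in at least $\eta n^{k-2}$ edges. Every vertex lies in at least $0.6n$ heavy pairs. Indeed, all pairs are heavy if $d\ge2$, and for $d=1$ this follows from $\tau\ge1-e^{-1/2}>0.39>0.6^{k-1}$. So any two vertices have at least $0.2n$ common heavy neighbors. Consequently, they are the ends of a link whose other vertices avoid any prescribed set of at most $\eta n/2$ vertices.

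\emph{Step 2: switches.} A $(2k-2)$-set $A$ is a \emph{switch} for $\{x,y\}$ if $A\cup\{x\}$ and $A\cup\{y\}$ are the vertex sets of two links with the same ends. If $x$ and $y$ lie in different parts of a copy of $K(2,\dots,2)$, then the other vertices of the copy form a switch. The two vertices of a third part serve as the ends.

Call a pair \emph{good} if it has at least $c_1n^{2k-2}$ switches. At most $\varepsilon n^2$ heavy pairs fail to be good. Otherwise at least $\varepsilon\eta n^k$ ordered edges would begin with such a pair. By $k$ applications of the Cauchy--Schwarz inequality, they would form at least $\frac12(\varepsilon\eta)^{2^k}n^{2k}$ labelled copies of $K(2,\dots,2)$, and one of these pairs would be good.

Call a vertex \emph{ordinary} if it lies in at least $0.55n$ good pairs. All but at most $40\varepsilon n$ vertices are ordinary, and any two ordinary vertices have at least $0.1n$ common good neighbors.

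\emph{Step 3: absorbers.} Let $S=\{s_1,\dots,s_{k-1}\}$ consist of ordinary vertices. The ordinary vertices span positive edge density, so by H\"older's inequality they span $\Omega(n^{3k})$ copies of $K(3,\dots,3)$. In such a copy, take a three-edge path $P'$ with its ends in the third part and its two vertices of degree two in the first and second parts. There is a link $P$ with the same ends and $V(P)\subset V(P')$. Write $V(P')\setminus V(P)=\{s_1',\dots,s_{k-1}'\}$.

For each $i$, choose a common good neighbor $z_i$ of $s_i$ and $s_i'$, a switch $A_i$ for $\{s_i,z_i\}$, and a switch $A_i'$ for $\{z_i,s_i'\}$. Keep all choices disjoint from each other and from $S$. The system of links on
\[
V(P),\qquad A_i\cup\{z_i\},\qquad A_i'\cup\{s_i'\}\qquad(1\le i<k)
\]
is an \emph{absorber} for $S$. It can be replaced by the paths on $V(P')$, $A_i\cup\{s_i\}$ and $A_i'\cup\{z_i\}$, which have the same ends and cover $S$ in addition. Regard absorbers as ordered $q$-tuples of vertices, where $q=(2k-1)^2$. Every such $S$ then has at least $c_2n^q$ absorbers.

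Select each $q$-tuple independently with probability $\beta n^{1-q}$. By the Chernoff and Markov inequalities, with positive probability we select at most $2\beta n$ tuples, with $O(\beta^2n)$ intersecting pairs and at least $c_2\beta n/2$ absorbers for each $S$. Discard the intersecting tuples and those that are not absorbers. This leaves disjoint absorbers, at least $c_2\beta n/4$ for each $S$. By Step 1, we can join all their links and all remaining non-ordinary vertices into one path $P_0$ on $O(\varepsilon n)$ vertices.

\emph{Step 4: the cycle.} By Step 1, every pair is joined by $\Omega(\eta n)$ internally disjoint links with their other vertices outside $P_0$. Keep each vertex outside $P_0$ with probability $\rho$. By the Chernoff bound, we obtain a set $Z$ of at most $2\rho n$ vertices through which every pair has $\Omega(\rho^{2k-3}\eta n)$ internally disjoint links.

Apply Theorem~\ref{thm:tiling} to $H-V(P_0)-Z$ to cover all but at most $\rho n$ of its vertices by copies of $K(L,L,2L,\dots,2L)$. Each copy has a spanning loose cycle whose vertices of degree two alternate between the first two parts. Deleting one edge gives a path that misses $k-2$ vertices of the copy. There are at most $n/L$ such paths, so we can join them and $P_0$ into one loose cycle by disjoint links through $Z$.

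At most $4\rho n$ vertices are left. All are ordinary, and their number is divisible by $k-1$. Split them into $(k-1)$-sets and insert each set with its own absorber. The result is a loose Hamilton cycle.

\emph{Sharpness.} Take the construction from the proof of Theorem~\ref{thm:tiling} with part sizes $(1,1,2,\dots,2)$, and suppose that it has a loose Hamilton cycle. Give each vertex the reciprocal of its degree in the cycle. Each of the $n/(k-1)$ edges then carries the weights $\frac12,\frac12,1,\dots,1$, so its vertices in $U$ have total weight at least $(k-1)W_r$. Summing over the edges gives $|U|\ge W_rn$, a contradiction.
\end{proof}

\end{document}
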